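\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\re}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{An Obata theorem for products of Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Yamabe equation on the product $(M^m\times X^n,g+h)$ of two closed Einstein manifolds, $m,n\geq2$, with Einstein constants $\rho_1\geq\rho_2$. We prove that every positive solution is constant along $M$, provided $\frac{\rho_1}{m-1}+\frac{\rho_2}{n-1}\neq0$. The factors need not have any symmetry, and the solution need not be minimizing or stable. In particular, on a product of two round spheres of arbitrary radii every positive solution depends on only one factor. It follows that such a product is a Yamabe metric if and only if it is stable, and that it is then, up to scale, the only metric of constant scalar curvature in its conformal class. For $S^2\times S^2$ this was conjectured by Petean. The proof replaces moving spheres by a two-point maximum principle for the boundary distance of a family of fillings of $M\times X$.
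\end{abstract}

\maketitle

\section{Introduction}

Let $(Z^N,G)$ be a closed Riemannian manifold with $N\geq3$ and scalar curvature $s_G$. All manifolds will be connected. Put $a_N=\frac{4(N-1)}{N-2}$ and $p=\frac{2N}{N-2}$. The Yamabe constant of $G$ is
$$Y(Z,G)=\inf_{u\neq0}\frac{\int_Z\left(a_N|\nabla u|^2+s_Gu^2\right)dv_G}{\|u\|_p^2}.$$
The positive critical points of this quotient solve the Yamabe equation $-a_N\Delta u+s_Gu=\lambda u^{p-1}$, which says that $u^{p-2}G$ has constant scalar curvature $\lambda$. The metrics given by minimizers are called Yamabe metrics. A Yamabe metric is in particular \emph{stable}: it satisfies $s_G\leq(N-1)\lambda_1(G)$, with $\lambda_1$ the first positive eigenvalue of $-\Delta$.

When $Y(Z,G)\leq0$ the solution is unique up to a constant factor. By Obata's theorem \cite{Obata} the same holds when $G$ is Einstein and not a round sphere. Beyond the Einstein case few positive Yamabe constants are known, and the first examples to understand are the products $(M^m\times X^n,g+h)$ of two Einstein manifolds. Uniqueness fails there: if $X$ is large there are many solutions which are functions on $X$ \cite{Petean,LPZ,HP}. Following Akutagawa, Florit and Petean \cite{AFP}, write $Y_X(M\times X,g+h)$ for the infimum of the quotient over functions on $X$. One would like to know whether $Y=Y_X$ and, more strongly, whether \emph{every} positive solution depends on only one factor. This question is stated in \cite{PB}, where it is shown that the answer for sign-changing solutions on $S^n\times S^n$ is negative. It is also tied to the behavior of the Yamabe invariant under surgery \cite{ADH}.

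For $S^m\times S^1$ the answer is affirmative, by conformal flatness and the method of moving planes \cite{GNN,CGS,Schoen}. Dolbeault, Esteban and Loss \cite{DEL} proved symmetry results on cylinders $M\times\re$ by a nonlinear flow. When both factors have dimension at least two the known results are partial. The product metric is a Yamabe metric if it is close enough to an Einstein metric, by a compactness argument of B\"ohm, Wang and Ziller \cite{BWZ}; see also \cite{Simanca} for the metrics of the minimal Clifford hypersurfaces. Symmetrization gives a minimizer on $S^m\times S^n$ which is radial in each factor \cite{Sung}. In the limit case $M\times\re^n$, with $s_g=m(m-1)$, Petean and Ruiz \cite{PR} showed that the $Y_{\re^n}$-minimizer is stable exactly when $\lambda_1(g)$ is at least a constant $\lambda(m,n)$. They found numerically that $\lambda(m,n)\leq m$ for $m+n\leq9$.

Our main result answers the question for all positive solutions.

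\begin{Theorem}\label{main}
Let $(M^m,g)$ and $(X^n,h)$ be closed manifolds, $m,n\geq2$, with $\Ric_g=\rho_1g$, $\Ric_h=\rho_2h$ and $\rho_1\geq\rho_2$. Assume that
$$\frac{\rho_1}{m-1}+\frac{\rho_2}{n-1}\neq0.$$
If $u>0$ and $u^{p-2}(g+h)$ has constant scalar curvature, then $u$ is a function on $X$. In particular $Y(M\times X,g+h)=Y_X(M\times X,g+h)$.
\end{Theorem}

The excluded case is that of the special Einstein products of \cite{GL}, and we do not treat it. The strict inequalities on which the proof rests become equalities there. This reflects the fact that the conclusion is false on the non-compact special product $S^m\times\mathbb H^n$.

Only lower bounds on the Ricci curvatures are needed:

\begin{Theorem}\label{ricci}
Let $(M^m,g)$ and $(X^n,h)$ be closed, $m,n\geq2$, $N=m+n$. Assume $\Ric_g\geq(m-1)g$ and $\Ric_h\geq\rho_2h$, where $\rho_2<m-1$ and $\rho_2\neq-(n-1)$. Let $s=m(m-1)+n\rho_2$. Then every smooth positive solution of
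\begin{equation}\label{yam}
-a_N\Delta_{g+h}u+su=u^{p-1}
\end{equation}
is constant along $M$.
\end{Theorem}

Theorem \ref{main} reduces the critical equation on $M\times X$ to a subcritical one on $X$. Combined with the uniqueness theorem of Bidaut-V\'eron and V\'eron \cite{BVV}, it extends Obata's uniqueness to an explicit range of products.

\begin{Corollary}\label{unique}
In the situation of Theorem \ref{main}, suppose $0<\rho_2\leq\rho_1\leq\frac n{n-1}\rho_2$. Then $g+h$ is, up to scale, the only metric of constant scalar curvature in its conformal class.
\end{Corollary}

The range is sharp. Let $g_0^m$ be the metric of curvature $1$ on $S^m$.

\begin{Corollary}\label{spheres}
For $G_t=g_0^m+tg_0^n$ on $S^m\times S^n$, $m,n\geq2$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\frac{n-1}m\leq t\leq\frac n{m-1}$;
\item[(b)] $G_t$ is, up to scale, the only metric of constant scalar curvature in $[G_t]$;
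\item[(c)] $G_t$ is a Yamabe metric;
\item[(d)] $G_t$ is stable.
\end{enumerate}
\end{Corollary}

For $m=n=2$, the implication from (a) to (b) and (c) was conjectured in \cite{Petean}. It gives $Y(S^2\times S^2,G_t)=8\pi(t^{1/2}+t^{-1/2})$ for $\frac12\leq t\leq2$.

The theorem also explains the numerical table of \cite{PR}. By \cite[Theorem 1.1]{AFP}, if $s_g>0$ then the constants $Y$ and $Y_X$ of $g+th$ converge, as $t\to\infty$, to the constants $Y$ and $Y_{\re^n}$ of $M\times\re^n$. Taking for $X$ a flat torus, the two limits agree when $g$ is Einstein. The $Y_{\re^n}$-minimizer on $S^m\times\re^n$ is then stable, so $\lambda(m,n)\leq m$.

We now describe the proof. The product $S^m\times\mathbb H^n$ is the boundary of each tube around $\mathbb H^n\subset\mathbb H^{N+1}$. In this model the method of moving spheres amounts to shrinking the tube for as long as $f=-\frac2{N-2}\log u$ stays $1$-Lipschitz for the \emph{hyperbolic} distance between boundary points. This formulation uses no reflections, so it makes sense for any filling of $M\times X$. In Section 2 we give a curvature condition on a doubly warped filling under which the Lipschitz constant of $f$ cannot equal $1$. We call such fillings barriers. In Sections 3 and 4 we construct barriers of all sizes, and in Section 5 we pass from the large ones to the small ones.

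The doubling of variables in Section 2 is in the spirit of Ishii and Lions \cite{IL} and of Andrews and Clutterbuck \cite{AC}. Our ordinary differential equations modify those for doubly warped Einstein metrics (see \cite{Bohm}), and we solve them by a shooting argument of Wa\.zewski type.

\section{A two-point maximum principle on $(M\times X,g+h)$}

Until the end of the proof of Theorem \ref{ricci} we assume its hypotheses. We write
$$G=g+h,\qquad \rho_1=m-1,\qquad m_1=m,\qquad m_2=n,\qquad J=\frac s{2(N-1)}.$$
With $u=e^{-(N-2)f/2}$, equation \eqref{yam} becomes
\begin{equation}\label{feq}
e^{2f}\Big(\Delta f-\frac{N-2}2|df|_G^2+J\Big)=\text{constant}.
\end{equation}

On $[0,\ell]\times M\times X$ consider a metric
$$\bar g=dr^2+A(r)^2g+B(r)^2h,\qquad A(0)=0.$$
The factor $M$ collapses along the \emph{core} $\{r=0\}$. We get a compact length space $W$ with boundary $\{r=\ell\}=M\times X$, and we call its distance $\bar d$. Put
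$$a=A^2,\quad b=B^2,\quad \chi=ma+nb,\quad \kappa_1=\frac{A'}A,\quad\kappa_2=\frac{B'}B,\quad\mu_1=a\kappa_1,\quad\mu_2=b\kappa_2,$$
$$H=m\kappa_1+n\kappa_2,\qquad H_1=H-\kappa_2,\qquad H_2=H-\kappa_1.$$
The tensor $\Ric_{\bar g}+N\bar g$ is bounded below, in the directions of $\partial_r$, $M$ and $X$ respectively, by
$$R_0=N-m\frac{A''}A-n\frac{B''}B,\quad R_1=N+\frac{\rho_1}a-\frac{A''}A-\kappa_1H_2,\quad R_2=N+\frac{\rho_2}b-\frac{B''}B-\kappa_2H_1.$$
We also need the first order quantities
$$E_1=A'^2+(N-1)a+\rho_1-\chi-2J,\qquad E_2=B'^2+(N-1)b+\rho_2-\chi-2J.$$

\begin{Definition}\label{barrier}
Let $A,B\in C^2[0,\ell]$ and $q\in C^1[0,\ell]$ be smooth on $[0,\ell)$, with $A$ odd and $B,q$ even at $0$. Assume that $A'(0)=1$, $B(0)>0$, that $A',B'>0$ on $(0,\ell]$, that $q>0$ on $[0,\ell)$ and that $q(\ell)=0$. Put $Q_1=a+q$ and $Q_2=b+q$. We call $(A,B,q)$ a \emph{barrier} if on $(0,\ell]$
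\begin{equation}\label{bar}
R_0=mR_1+nR_2,\qquad E_i+qR_i>\frac{Q_i'^2}{4Q_i}\quad(i=1,2).
\end{equation}
\end{Definition}

For comparison, in the excluded case $\rho_2=-(n-1)$ the tube $A=\sinh r$, $B=\cosh r$, with $q=a(\ell)-a$, makes all the terms in \eqref{bar} vanish.

\begin{Proposition}\label{twopoint}
Let $f$ solve \eqref{feq} on $M\times X$. For every barrier, the number
$$\Lambda=\sup_{z_0\neq z_1}\frac{f(z_1)-f(z_0)}{\bar d(z_0,z_1)}$$
is different from $1$.
\end{Proposition}

\begin{proof}
Suppose $\Lambda=1$. Near the diagonal $\bar d$ is asymptotic to the distance of the boundary metric $G_\ell=a(\ell)g+b(\ell)h$. By compactness, either the supremum is attained or $\max|df|_{G_\ell}=1$. Let $\Pi_1,\Pi_2$ be the projections onto $TM$ and $TX$. Note that $G$ and $G_\ell$ have the same Levi-Civita connection.

\medskip
\noindent\emph{Case 1: $f(z_1)-f(z_0)=\bar d(z_0,z_1)>0$.}
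Let $t_j=f(z_j)$ and let $\zeta:[t_0,t_1]\to W$ be a unit speed shortest curve from $z_0$ to $z_1$.

Extend $A,B$ slightly beyond $\ell$ as increasing functions. Projecting back to $W$ does not increase lengths, so away from the core $\zeta$ is a geodesic of the extended metric. Write $T=\dot\zeta=\dot r\,\partial_r+T_1+T_2$, where $T_i=\Pi_iT$. Since $\ddot r=\kappa_1|T_1|^2+\kappa_2|T_2|^2$, the curve meets the boundary only at its ends, and transversally.

Suppose that $\zeta$ meets the core. Let $\theta_0\leq\pi$ be the $g$-distance between the $M$-components of $z_0$ and $z_1$. Consider the metric $dr^2+A^2d\theta^2+B^2h$ on $D^2\times X$, which is smooth at $r=0$. Any curve there can be folded into the sector $0\leq\theta\leq\theta_0$, and then sent to $W$ along a shortest geodesic of $M$, without increasing its length. Keep the $r$ and $X$ components of $\zeta$, and set $\theta=0$ until it first meets the core and $\theta=\theta_0$ afterwards. The resulting curve in $D^2\times X$ is then minimizing, hence smooth. It crosses the totally geodesic core transversally, so $\theta_0=\pi$. By Cheng's maximal diameter theorem \cite{Cheng}, $M$ is the unit sphere. In that case $W$, $\chi$ and the tensor $Q$ below are smooth across the core, and $\zeta$ meets the core at isolated times. The computation that follows is therefore valid in all cases.

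The quantity $L=a|T_1|^2+b|T_2|^2$ is constant along $\zeta$. By the first variation formula $df=\bar g(T,\cdot)$ on $T(M\times X)$ at both ends, so that
$$|df|_G^2(z_0)=|df|_G^2(z_1)=L.$$

We now choose the variation fields. Let
$$Q=qI+a\Pi_1+b\Pi_2,$$
let $\Pi_\perp$ be the projection onto $T^\perp$, and let $Q_\perp=\Pi_\perp Q\Pi_\perp$. By transversality $Q_\perp$ is positive definite on $T^\perp$ for all $t\in[t_0,t_1]$. So there is a unique symmetric $S$ with $ST=0$ and $\dot Q_\perp=SQ_\perp+Q_\perp S$. We claim that
\begin{equation}\label{cost}
\tr(SQS)\leq\sum_{i=1}^2\frac{Q_i'^2}{4Q_i}\big(m_i\dot r^2+|T_i|^2\big).
\end{equation}
Indeed $\dot\Pi_i=-\kappa_i(\partial_r\otimes T_i+T_i\otimes\partial_r)$, which gives
$$\dot Q-\frac{q'}2(\partial_r\otimes T+T\otimes\partial_r)=\sum_iQ_i'\Big(\dot r\,\Pi_i-\frac12(\partial_r\otimes T_i+T_i\otimes\partial_r)\Big).$$
Since $ST=0$ we obtain, for the Hilbert--Schmidt product,
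$$\tr(SQS)=\frac12\tr(S\dot Q)=\sum_i\frac{Q_i'}2\big\langle S\Pi_i,\ \dot r\,\Pi_i-\bar g(T_i,\cdot)\partial_r\big\rangle.$$
The second entry has squared norm $m_i\dot r^2+|T_i|^2$, and $\sum_iQ_i|S\Pi_i|^2\leq\tr(SQS)$. So \eqref{cost} follows from the Cauchy--Schwarz inequality.

On the boundary $Q=\sum_jv_j\otimes v_j$ for any $G$-orthonormal basis $v_1,\dots,v_N$. Take such a basis at $z_0$ and solve $\dot Z_j=SZ_j$ with $Z_j(t_0)=\Pi_\perp v_j$. Then $\sum_jZ_j\otimes Z_j=Q_\perp$ for all $t$, since both sides solve the same linear equation. At $z_1$ the map $\Pi_\perp$ is an isomorphism from $T(M\times X)$ to $T^\perp$. Hence $Z_j(t_1)=\Pi_\perp w_j$ for a $G$-orthonormal basis $w_j$.

For each $j$ take a variation of $\zeta$ with normal component $e^tZ_j$, whose ends move along the $G$-geodesics with velocities $e^{t_0}v_j$ and $e^{t_1}w_j$. The length of the varied curve is at least the increment of $f$ between its ends, with equality at $\zeta$. Compare second derivatives and sum over $j$. Put $\psi=\tr Q_\perp$ and $\mathcal R=\bar R(\cdot,T)T$, and let $[\,\cdot\,]$ denote the increment from $t_0$ to $t_1$. We get
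$$\big[e^{2t}\Delta f\big]\leq\int_{t_0}^{t_1}e^{2t}\big(\psi+\dot\psi+\tr(SQS)-\tr(Q\mathcal R)\big)dt-\frac12\big[e^{2t}\dot\chi\big].$$
The last term comes from the second fundamental form of the boundary, whose $G$-trace is $\chi'/2$.

Integrate $\dot\psi$ by parts, note that $\psi=\chi-L$ at the ends, and use \eqref{feq}. With $\mathcal K=\Pi_\perp+\mathcal R$ this gives
\begin{align}
0&\leq\Big[e^{2t}\Big(\chi-\frac12\dot\chi+J-\frac N2L\Big)\Big]+\int_{t_0}^{t_1}e^{2t}\big(\tr(SQS)-\tr(Q\mathcal K)\big)dt\nonumber\\
&=\int_{t_0}^{t_1}e^{2t}\big(\tr(SQS)-\mathcal Z\big)dt,\label{second}
\end{align}
where $\mathcal Z=\frac12\ddot\chi-2\chi-2J+NL+\tr(Q\mathcal K)$. The formulas for a doubly warped product give
\begin{align*}
\ddot\chi&=\chi''\dot r^2+\chi'\big(\kappa_1|T_1|^2+\kappa_2|T_2|^2\big),\\
\tr\mathcal K&\geq R_0\dot r^2+R_1|T_1|^2+R_2|T_2|^2,\\
\tr(\Pi_1\mathcal K)&\geq m\Big(1-\frac{A''}A\Big)\dot r^2+\Big((m-1)(1-\kappa_1^2)+\frac{\rho_1}a\Big)|T_1|^2+m(1-\kappa_1\kappa_2)|T_2|^2,
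\end{align*}
and the symmetric bound for $\tr(\Pi_2\mathcal K)$. Insert these in $\mathcal Z$ and use $1=\dot r^2+|T_1|^2+|T_2|^2$. The coefficient of $|T_i|^2$ is $E_i+qR_i$. The coefficient of $\dot r^2$ is
$$mA'^2+nB'^2-\chi-2J+qR_0=\sum_im_i(E_i+qR_i).$$
Therefore $\mathcal Z\geq\sum_i(E_i+qR_i)(m_i\dot r^2+|T_i|^2)$. By \eqref{bar} and \eqref{cost}, $\mathcal Z>\tr(SQS)$ away from the core. This contradicts \eqref{second}.

\medskip
\noindent\emph{Case 2: $\Psi=\frac12|df|^2_{G_\ell}$ attains the maximum value $\frac12$ at a point $z$.}
All functions of $r$ are now evaluated at $\ell$, where $Q_1=a$ and $Q_2=b$. Let $T$ be the $G_\ell$-gradient of $f$ at $z$, so that the $G$-gradient is $\nabla f=QT$. Put
$$x_i=|\Pi_iT|^2_{G_\ell},\qquad \kappa=\kappa_1x_1+\kappa_2x_2,\qquad L=|df|_G^2=ax_1+bx_2.$$
We have $x_1+x_2=1$, $Tf=1$ and $\nabla^2f(T,\cdot)=0$.

Let $\zeta$ be the $G$-geodesic with $\dot\zeta(0)=T$. The curve $\big(\ell-\frac\kappa2(\varepsilon^2-t^2),\zeta(t)\big)$, $|t|\leq\varepsilon$, has length $2\varepsilon-\frac13\kappa^2\varepsilon^3+o(\varepsilon^3)$. This length is at least $f(\zeta(\varepsilon))-f(\zeta(-\varepsilon))$. Hence
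$$\nabla^2\Psi(T,T)=\nabla^3f(T,T,T)\leq-\kappa^2.$$
Since $\nabla^2\Psi\leq0$ and $|T|_G^2=\sum x_i/Q_i$, we obtain
\begin{equation}\label{upper}
\Delta\Psi\leq-\frac{\kappa^2}{|T|_G^2}\leq q'\kappa+\frac{q'^2}4|T|_G^2=\sum_ix_i\Big(\frac{Q_i'^2}{4Q_i}-\mu_i\kappa_i\Big).
\end{equation}

On the other hand, Bochner's formula on $(M\times X,G)$ gives
$$\Delta\Psi=\tr\big(Q^{-1}(\nabla^2f)^2\big)+\Ric_G(T,QT)+T(\Delta f).$$
By \eqref{feq}, $T(\Delta f)=-2\Delta f+(N-2)L-2J$. Expanding $\tr\big(Q^{-1}(\nabla^2f-Q+\nabla f\otimes\nabla f)^2\big)\geq0$ gives $\tr(Q^{-1}(\nabla^2f)^2)-2\Delta f\geq L-\chi$. So
$$\Delta\Psi\geq(N-1)L-\chi-2J+\rho_1x_1+\rho_2x_2=\sum_ix_i(E_i-\mu_i\kappa_i).$$
Together with \eqref{upper} this contradicts \eqref{bar} at $r=\ell$.
\end{proof}

\section{The differential equations for the barriers}

Put
$$c=\frac{m-\rho_2}{N-1},\qquad\delta_*=c-\frac1{N-1},$$
so that $2J=m-nc$. Our hypotheses on $\rho_2$ say that $\delta_*>0$ and $c\neq1$. Integrating \eqref{yam} shows that $s>0$, so we may also assume $c<m$. We use the notation
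$$\delta=b-a,\qquad\sigma=\kappa_1-\kappa_2=H_1-H_2,\qquad\nu=\mu_1-\mu_2=-\frac{\delta'}2,\qquad k=\frac{\mu_2}{\mu_1}=\frac{db}{da}.$$
Then
\begin{equation}\label{E}
\begin{gathered}
E_1=A'^2-a-1+n(c-\delta),\qquad E_2=B'^2-a-(m-1)(c-\delta),\\
E_1-E_2=A'^2-B'^2-(N-1)(\delta-\delta_*).
\end{gathered}
\end{equation}

The condition $R_0=mR_1+nR_2$ holds if and only if there is a function $\gamma$ with
\begin{equation}\label{C}
\kappa_1H_2=N-1+\frac{\rho_1}a+n\gamma,\qquad\kappa_2H_1=N-1+\frac{\rho_2}b-m\gamma.
\end{equation}
We introduce two pairs of weights, each with sum $1$:
\begin{align*}
(\omega_1,\omega_2)&=\frac{\big((m-1)Q_2,\ nQ_1\big)}D,& D&=nQ_1+(m-1)Q_2,\\
(\tau_1,\tau_2)&=\frac{\big((m-1)^2Q_2,\ mnQ_1\big)}{\tilde D},& \tilde D&=mnQ_1+(m-1)^2Q_2.
\end{align*}
They satisfy $\tau_2-\omega_2=\tau_1\tau_2/(m-\tau_2)$. Put
\begin{gather*}
\mu=\omega_1\mu_1+\omega_2\mu_2,\qquad\hat\mu=\tau_1\mu_1+\tau_2\mu_2,\\
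\hat H=\tau_1H_1+\tau_2H_2=(m-\tau_2)\kappa_1+(n-\tau_1)\kappa_2,\qquad P=\frac1q\Big(\frac{\tau_1E_1}n-\frac{\tau_2E_2}m\Big).
\end{gather*}
Our system consists of \eqref{C} together with
\begin{equation}\label{ode}
q'=-2\mu,\qquad\frac{A''}A=1-n\gamma+\frac{nH_1}{\hat H}P,\qquad\frac{B''}B=1+m\gamma-\frac{mH_2}{\hat H}P.
\end{equation}
The last two equations say that $R_1=-nH_1P/\hat H$ and $R_2=mH_2P/\hat H$. The first gives
\begin{equation}\label{Q}
Q_1'=2\omega_2\nu,\qquad Q_2'=-2\omega_1\nu,\qquad Q_1^{m-1}Q_2^n=\text{constant}.
\end{equation}

\begin{Lemma}\label{local}
For $b_0,q_0>0$ the system has an analytic solution near $r=0$, with $A$ odd, $B,q$ even, $A'(0)=1$, $b(0)=b_0$ and $q(0)=q_0$. It depends analytically on $(b_0,q_0)$, and at $r=0$
\begin{equation}\label{initial}
P=\frac{(m-\tau_2)(c-b_0)}{mq_0},\qquad(m+1)k=m+b_0-(c-b_0)\Big(N-1+\frac{(m-1)b_0}{q_0}\Big).
\end{equation}
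\end{Lemma}

\begin{proof}
Take $a$ as the independent variable. Eliminating $\gamma$ from \eqref{C} gives
$$A'^2\Big(m(m-1)+2mn\frac{ak}b+n(n-1)\frac{a^2k^2}{b^2}\Big)=m(m-1)+a\Big(N(N-1)+\frac{n\rho_2}b\Big).$$
So $A'^2$ is an analytic function of $(a,b,k)$ near $a=0$, equal to $1$ at $a=0$. It follows that $\kappa_2/\kappa_1=ak/b$, $\kappa_1\kappa_2=A'^2k/b$, $\gamma$, $P$ and $H_i/\hat H$ are analytic functions of $(a,b,q,k)$. The equations for $q$ and $B$ take the form
$$\frac{db}{da}=k,\qquad\frac{dq}{da}=-\omega_1-\omega_2k,\qquad2a\frac{dk}{da}+(m+1)k=\Theta_0(b,q)+a\,\Theta_1(a,b,q,k).$$
Here $\Theta_0,\Theta_1$ are analytic, and $\Theta_0(b_0,q_0)$ is the right side of the second formula in \eqref{initial}. The last equation can be written as
$$k(a)=\frac12\int_0^1t^{(m-1)/2}(\Theta_0+a\Theta_1)(ta)\,dt.$$
With $b,q$ determined from $k$ by the first two equations, this is a contraction for holomorphic $k$ on a small disc, locally uniformly in $(b_0,q_0)$. We recover $r$ from $dr=dA/A'$. Finally, differentiating \eqref{C} and eliminating $\gamma'$ gives $mH_2R_1+nH_1R_2=0$. So the equation for $A$ follows from the one for $B$.
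\end{proof}

We continue this solution of \eqref{ode}, with $\gamma$ defined by the second equation in \eqref{C}, as long as $A,B,q,\hat H$ are positive. The first equation in \eqref{C} persists by analyticity.

\begin{Lemma}\label{ident}
Put $D_1=(n-1)a+mb$, $D_2=na+(m-1)b$ and $\hat D=\tau_1D_1+\tau_2D_2$. Along a solution,
\begin{gather}
(N-1)E_1=n(H_1\nu-D_1\gamma),\qquad(N-1)E_2=m(D_2\gamma-H_2\nu),\label{i1}\\
mE_1+(n-1)E_2=m(\kappa_1\nu-b\gamma),\qquad E_1-E_2=H\nu-(na+mb)\gamma,\label{i2}\\
\hat H\nu=\hat D\gamma+(N-1)qP,\label{i3}\\
E_1+qR_1=\frac{n\tau_2\gamma\nu}{\hat H},\qquad E_2+qR_2=\frac{m\tau_1\gamma\nu}{\hat H},\label{i4}\\
\frac q2P'=\nu+\hat\mu(2P-\gamma)+\tau_1\tau_2\nu\left\{\frac P{m-\tau_2}+\frac{\sigma P}{\hat H}-\frac{(N-1)(\sigma qP+\gamma\nu)}{\hat HD}\right\}.\label{P}
\end{gather}
\end{Lemma}

\begin{proof}
By the definition of $J$,
$$(N-1)E_1=(N-1)a\kappa_1^2+(n-1)\big(\rho_1+(N-1)a\big)-n\big(\rho_2+(N-1)b\big).$$
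Substituting \eqref{C} gives the first identity in \eqref{i1}, and the second is symmetric. Identities \eqref{i2} and \eqref{i3} are linear combinations of these. Since $H_1D_2-H_2D_1=(N-1)\nu$, we also get $H_2E_1/n+H_1E_2/m=\gamma\nu$. Combining this with the definition of $P$,
$$\hat H\frac{E_1}n=H_1qP+\tau_2\gamma\nu,\qquad\hat H\frac{E_2}m=-H_2qP+\tau_1\gamma\nu,$$
which is \eqref{i4}. From \eqref{E}, \eqref{ode} and \eqref{Q},
$$\frac{E_1'}{2n}=\nu-\mu_1\gamma+\frac{\mu_1H_1}{\hat H}P,\qquad-\frac{E_2'}{2m}=\nu-\mu_2\gamma+\frac{\mu_2H_2}{\hat H}P,\qquad\frac{\tau_2'}2=\frac{(N-1)\tau_1\tau_2\nu}D.$$
Hence, with $\bar\mu=(\tau_1H_1\mu_1+\tau_2H_2\mu_2)/\hat H$,
\begin{equation}\label{qP}
\frac12(qP)'=\nu-\hat\mu\gamma+\bar\mu P-\frac{(N-1)\tau_1\tau_2\nu}{\hat HD}(\sigma qP+\gamma\nu).
\end{equation}
Now \eqref{P} follows from $q'=-2\mu$, $\mu=\hat\mu+\tau_1\tau_2\nu/(m-\tau_2)$ and $\bar\mu=\hat\mu+\tau_1\tau_2\nu\sigma/\hat H$.
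\end{proof}

\begin{Lemma}\label{criterion}
Suppose that a solution on $[0,\ell)$ extends as a $C^1$ triple to $[0,\ell]$, with $q(\ell)=0$ and $\kappa_1,\kappa_2>0$ on $(0,\ell]$. Then $P$ extends continuously to $\ell$, the right side of \eqref{P} vanishes there, and $A,B\in C^2[0,\ell]$. If moreover $\gamma\nu>0$ and $P/\gamma\leq1$ on $(0,\ell]$, the solution is a barrier.
\end{Lemma}

\begin{proof}
We have $q'(\ell)<0$, and $qP$ is continuous up to $\ell$ by \eqref{i3}. By \eqref{qP}, near $\ell$
$$(qP)'=\frac{2\bar\mu}q\,(qP)+O(1),\qquad \bar\mu(\ell)>0.$$
Since $\int^\ell dr/q=\infty$, a bounded solution of this equation is $O(\ell-r)$. So $P$ is bounded. The same equation reads $qP'=2(\mu+\bar\mu)(P-P_*)$, with $P_*$ continuous up to $\ell$. If $P$ did not tend to $P_*(\ell)$ it would therefore be unbounded. This proves the first assertions.

By \eqref{Q} and \eqref{i4}, for both values of $i$,
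$$\frac{E_i+qR_i}{Q_i'^2/4Q_i}=\frac{mD^2}{\tilde D}\cdot\frac\gamma{\hat H\nu}.$$
By \eqref{i3} and the hypotheses,
$$0<\frac{\hat H\nu}\gamma\leq\hat D+(N-1)q=(n-\tau_1)Q_1+(m-\tau_2)Q_2=\frac{mD^2-(m-1)(N-1)Q_1Q_2}{\tilde D}.$$
So the ratio above is greater than $1$, and \eqref{bar} holds.
\end{proof}

To control $P/\gamma$ when $c<1$ we use the functions
$$U=\gamma+\kappa_1\kappa_2-1,\qquad\eta=\frac{\sigma U}{H+\sigma}.$$
Like $\gamma$ and $P$, they are analytic functions of $a$ near $0$. By \eqref{C}, $mbU=(n-1)(b-B'^2)+\rho_2$. Differentiating this, $\kappa_1\kappa_2$ and $\kappa_2/\kappa_1$ by means of \eqref{ode}, we obtain
\begin{align}
(bU)'&=-2(n-1)\mu_2\Big(\gamma-\frac{H_2}{\hat H}P\Big),\label{U}\\
\gamma'&=(H+\sigma)(\eta-\gamma+\vartheta P),\label{gamma}\\
\kappa_1^2\Big(\frac{\kappa_2}{\kappa_1}\Big)'&=\sigma(1+\kappa_1\kappa_2)+H\gamma-\frac{HH_2+n\kappa_2\sigma}{\hat H}P,\label{ratio}
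\end{align}
where
$$\vartheta=\frac{m(m-1)\kappa_1^2+2(m-1)(n-1)\kappa_1\kappa_2+n(n-1)\kappa_2^2}{(H+\sigma)\hat H}.$$
If $\kappa_1>\kappa_2\geq0$ then $\hat H\geq H_2$, and expanding $(H+\sigma)H_2$ shows that $0<\vartheta<1$. The same holds for the limit of $\vartheta$ at $r=0$. Since $H+\sigma\to\infty$ there, \eqref{gamma} gives
\begin{equation}\label{core}
\gamma=\eta+\vartheta P\qquad\text{at }r=0.
\end{equation}

\begin{Lemma}\label{mono}
Suppose that $0<P\leq\max\{\gamma/2,\eta\}$ at some $r\geq0$. If $r>0$, suppose also that $\kappa_1>\kappa_2>0$ and $\gamma\geq\eta$ there. Then at that point $P\leq\gamma$, $k>0$ and $\frac d{da}(\kappa_2/\kappa_1)>0$. If $\eta\geq0$, then also $d\eta/da\leq0$.
\end{Lemma}

\begin{proof}
We have $\gamma\geq\eta$, by \eqref{core} if $r=0$, and hence $P\leq\gamma$. At $r=0$ we get $\frac d{da}(\kappa_2/\kappa_1)=k/b=B''/B\geq1$. For $r>0$, since $n\kappa_2\leq H_2\leq\hat H$, the right side of \eqref{ratio} is at least
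$$\sigma(1+\kappa_1\kappa_2)+H\gamma-(H+\sigma)P.$$
This is positive if $P\leq\gamma/2$, because $\sigma<H$. If $P\leq\eta$ it is at least $2\sigma+(H-\sigma)\gamma>0$. Finally, $bU$ is non-increasing by \eqref{U}, $b$ is increasing, and $\sigma/(H+\sigma)$ is a positive decreasing function of $\kappa_2/\kappa_1$. This gives the last claim.
\end{proof}

\section{Existence of barriers}

Let $b_*=\delta_*$ if $c<1$ and $b_*=1$ if $c>1$. We take the initial values $(b_0,q_0)$ in the strip $\mathcal P=[b_*,c]\times(0,\infty)$, and follow the solution while it satisfies
\begin{equation}\label{region}
\begin{cases}
P>0,\quad P<\max\{\gamma/2,\eta\},\quad\delta>\delta_*&\text{if }c<1,\\
P>0,\quad k>1&\text{if }c>1.
\end{cases}
\end{equation}
Let $[0,\ell)$ be the largest interval on which the solution exists and \eqref{region} holds. We put $\ell=0$ if \eqref{region} fails at $r=0$.

\begin{Proposition}\label{shoot}
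For every point of $\mathcal P$ the number $\ell$ is finite, the solution is $C^1$ on $[0,\ell]$, and on $(0,\ell]$
\begin{equation}\label{bounds}
\kappa_1>1,\qquad\kappa_1>\kappa_2>0,\qquad a<b\leq(1+c)(1+a).
\end{equation}
The strip is the disjoint union of
$$\mathcal P_0=\{q(\ell)=0\},\quad\mathcal P_+=\{q(\ell)>0,\ P(\ell)>0\},\quad\mathcal P_-=\{q(\ell)>0,\ P(\ell)=0\}.$$
Every point of $\mathcal P_0$ gives a barrier. The sets $\mathcal P_+$ and $\mathcal P_-$ are open in $\mathcal P$, and contain the sides $\{b_0=b_*\}$ and $\{b_0=c\}$ respectively.
\end{Proposition}

\begin{proof}
By \eqref{initial}, $P(0)\geq0$, with equality only for $b_0=c$. For $b_0=b_*$ the last inequality in \eqref{region} fails at $r=0$; when $c>1$ this follows from \eqref{initial}. This proves the statement about the sides.

To prove openness we show two things. On $\mathcal P_+$, one of the inequalities in \eqref{region} other than $P>0$ is strictly reversed just after $\ell$. On $\mathcal P_-$, these other inequalities still hold at $\ell$, and $P<0$ just after $\ell$. Openness then follows from continuous dependence on $(b_0,q_0)$.

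\medskip
\noindent\emph{Step 1: bounds when $c<1$.}
Let $\ell>0$. By \eqref{core} and Lemma \ref{mono}, the inequalities $\kappa_1>\kappa_2>0$ and $\gamma>\eta$ hold for small $r>0$. While they hold we have $\gamma\geq P>0$, the ratio $\kappa_2/\kappa_1$ increases, and $\kappa_1>1$ by \eqref{C}.

We cannot reach $\sigma=0$, even at $\ell$. Indeed \eqref{C} would then give $N\gamma=\rho_2/b-\rho_1/a$, which is negative because $b>a$ and $\rho_1>\max\{\rho_2,0\}$. Nor can we reach $\gamma=\eta$ before $\ell$, since \eqref{gamma} and Lemma \ref{mono} would give $(\gamma-\eta)'>0$ there. So these inequalities hold on $(0,\ell)$.

By \eqref{i3}, $\nu>0$ on $(0,\ell)$. Hence $\delta<c$, and $a<Q_2\leq b_0+q_0$ by \eqref{Q}. As $\kappa_1>1$, the number $\ell$ is finite. By \eqref{C},
\begin{equation}\label{kappa}
m(m-1)\kappa_1^2\leq m\kappa_1H_2+n\kappa_2H_1=N(N-1)+\frac{m\rho_1}a+\frac{n\rho_2}b.
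\end{equation}
So $\kappa_i$, $\gamma$ and $P$ are bounded near $\ell$. The solution is therefore $C^1$ on $[0,\ell]$, and \eqref{bounds} holds.

Suppose $\gamma(\ell)=0$. Then $P\to0$, so $\nu=E_2=0$ at $\ell$ by \eqref{i3} and \eqref{i1}. By \eqref{E}, $\kappa_1\kappa_2=B'^2/a>1$ there. Thus $\eta>0=\gamma$ at $\ell$, a contradiction. So $\gamma>0$ and $\nu>0$ on $(0,\ell]$. If $q(\ell)=0$, the solution is a barrier by Lemma \ref{criterion}.

\medskip
\noindent\emph{Step 2: the set $\mathcal P_+$ when $c<1$.}
We differentiate with respect to $a$, so as to include the case $\ell=0$. We may assume $0<P\leq\max\{\gamma/2,\eta\}$ at $\ell$, since otherwise there is nothing to prove. Then $\gamma>0$, and \eqref{i3} gives $k<1$. At $r=0$ we use here that $\hat H\nu\to(m-\tau_2)(1-k)$. So $d\delta/da=k-1<0$, which settles the case $\delta(\ell)=\delta_*$.

Suppose now that $P=\max\{\gamma/2,\eta\}$ at $\ell$. We have
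$$\hat H\geq(m-\tau_2)\sigma,\qquad D\geq(N-1)(a+q),\qquad0\leq\nu=a\sigma-\delta\kappa_2\leq a\sigma,\qquad\gamma\leq2P.$$
So the expression in braces in \eqref{P} is at least $\frac{\sigma P}{\hat H}\big(2-\frac{q+2a}{q+a}\big)\geq0$. Dividing \eqref{P} by $\mu_1$ we get
$$q\,\frac{dP}{da}\geq1-k>0.$$
If $\eta=P$ then $d\eta/da\leq0$ by Lemma \ref{mono}. If $\gamma=2P$ then $\eta-\gamma+\vartheta P<0$; so $\ell>0$ by \eqref{core}, and $\gamma'<0$ by \eqref{gamma}. Therefore $P>\max\{\gamma/2,\eta\}$ just after $\ell$.

\medskip
\noindent\emph{Step 3: bounds when $c>1$.}
Let $\ell>0$. While $\kappa_1>0$ we have $\nu<0$ and $\kappa_2>0$, and $\gamma<0$ by \eqref{i3}. So $A''>A$ and $B''<B$. Consequently, on all of $(0,\ell)$,
$$\kappa_1\geq\coth r,\qquad0<\kappa_2\leq\tanh r,\qquad A\geq\sinh r,\qquad a<b\leq c\cosh^2r.$$
By \eqref{Q}, $a\leq Q_1\leq q_0$, so $\ell$ is finite. By \eqref{kappa}, $\kappa_i$ and $\gamma$ are bounded near $\ell$. The positive function $A''$ is thus integrable, and by \eqref{ode} so are $P$ and $B''$. Hence the solution is $C^1$ on $[0,\ell]$ and \eqref{bounds} holds.

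We claim that $B'<A$ on $(0,\ell)$. By \eqref{initial}, $1<k(0)\leq\frac{m+b_0}{m+1}$. Since $1<b_0<m^2$, this is less than $\sqrt{b_0}$. So $B'/A\to k(0)/\sqrt{b_0}<1$ as $r\to0$. While $B'<A$ we have $\kappa_1\kappa_2<B'^2/a<1$. The function $\xi=A'/B$ then satisfies $\xi'=\frac AB(A''/A-\kappa_1\kappa_2)>0$, so $\xi>b_0^{-1/2}>1/m$.

Suppose that $B'=A$ at a first point of $(0,\ell)$. There $\nu=AB(\xi-1)$, so $\xi<1$. By \eqref{i4} and $nH_1>(n-1)H_2$ we have $mE_1+(n-1)E_2>0$. Then \eqref{i2} gives $\gamma<\kappa_1\nu/b=\xi(\xi-1)$, and
$$(A-B')'\geq B(\xi-1-m\gamma)>B(1-\xi)(m\xi-1)>0.$$
This contradiction proves the claim. In particular $\kappa_1\kappa_2\leq1$ at $\ell$.

Next we show that $\nu(\ell)<0$ if $qP$ vanishes at $\ell$. Otherwise $\nu=\gamma=E_1=E_2=0$ at $\ell$. Also $P(\ell)=0$, by Lemma \ref{criterion} if $q(\ell)=0$. So
$$\nu'(\ell)=A'^2-B'^2-\delta=\delta(\kappa_1\kappa_2-1).$$
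Since $\nu'(\ell)\geq0$, we must have $\kappa_1\kappa_2=1$. With $\nu=0$ this means $A'=B$ and $B'=A$. Then \eqref{E} gives $\delta=c=1$, which is false.

So $\gamma<0$ and $\nu<0$ on $(0,\ell]$ whenever $qP$ vanishes at $\ell$. If $q(\ell)=0$, the solution is a barrier by Lemma \ref{criterion}.

\medskip
\noindent\emph{Step 4: the set $\mathcal P_+$ when $c>1$.}
We must show that $\nu>0$ just after $\ell$. This is clear if $k(\ell)<1$ or $\nu'(\ell)>0$. So assume $k=1$ and $\nu'=0$ at $\ell$; if $\ell=0$ this means $\nu=O(r^3)$. Put
$$E=E_1-E_2,\qquad R=R_2-R_1=\frac{(N-1)HP}{\hat H},\qquad\theta=\frac{mH_2}{(N-1)H}.$$
Then $R_2=\theta R$, and $\theta$ is an increasing function of $\kappa_2/\kappa_1$. From $\nu'=A'^2-B'^2+AA''-BB''$, together with \eqref{E}, \eqref{ode} and \eqref{i2}, we get
$$V:=\nu'+H\nu=2E+(N-2)\delta-(N-1)\delta_*+(a+\theta\delta)R.$$
From \eqref{i4} we get $qR=E+(m\tau_1-n\tau_2)\gamma\nu/\hat H$.

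At $\ell$ we have $V=0$, $R>0$ and $\gamma<0$. The function $\nu/\hat H$ and its $a$-derivative vanish there, and
$$\frac{d\delta}{da}=0,\qquad\frac{d(qR)}{da}=\frac{dE}{da}=\frac{A''}A-\frac{B''}B=R-N\gamma>0,\qquad\frac d{da}\Big(\frac{\kappa_2}{\kappa_1}\Big)=\frac\delta{b^2}>0.$$
Since $q$ decreases, $dR/da>0$, and therefore $dV/da>0$. So $(A^mB^n\nu)'=A^mB^nV$ is positive just after $\ell$, and so is $\nu$.

\medskip
\noindent\emph{Step 5: the set $\mathcal P_-$.}
If $\ell=0$ then $b_0=c$. At $r=0$ the number $k=\frac{m+c}{m+1}$ lies strictly between $1$ and $c$, and $\gamma=(1-k)/c$ by \eqref{C}. So the other inequalities in \eqref{region} hold at $0$. By \eqref{P},
$$q\,\frac{dP}{da}=(1-k)\Big(1-\frac{\tau_1+\tau_2k}c\Big)<0.$$

Let $\ell>0$, and evaluate everything at $\ell$. By Steps 1 and 3, $\gamma\nu>0$. So $E_1,E_2>0$ by \eqref{i4}. If $c>1$ we already know that $k>1$ and $B'^2\leq a$. If $c<1$ we know that $\gamma>0$, and \eqref{E} gives $B'^2>a$. In this case \eqref{i2} also gives
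$$E_1-E_2<E_1<\kappa_1\nu<A'^2-B'^2,$$
so that $\delta>\delta_*$ by \eqref{E}. In both cases, then, the other inequalities in \eqref{region} hold at $\ell$, and $\nu(B'^2-a)\geq0$.

From $E_2>0$, \eqref{i1} and $aH_2-\kappa_2D_2=(m-1)\nu$ we get $\gamma>H_2\nu/D_2\geq\kappa_2\nu/a$. Hence
$$\mu_2\gamma>\nu B'^2/a\geq\nu.$$
With $P=0$, equation \eqref{P} reads
$$\frac q2P'=\nu-\mu_2\gamma-\tau_1\gamma\nu\Big(1+\frac{(N-1)\tau_2\nu}{\hat HD}\Big).$$
The parenthesis is non-negative, because $\nu\geq-b\kappa_2$, $\hat H\geq(N-1)\kappa_2$ and $D\geq b$. So $P'(\ell)<0$.
\end{proof}

\section{Symmetry of the solutions}

\begin{proof}[Proof of Theorem \ref{ricci}]
Suppose that $f$ is not constant along $M$. By Propositions \ref{twopoint} and \ref{shoot}, the Lipschitz constant $\Lambda$ of $f$ is a function on the closed set $\mathcal P_0$ which never takes the value $1$.

This function is continuous. Indeed, let a sequence of points of $\mathcal P_0$, with lengths $\ell_j$, converge to a point with length $\ell$. For each $\varepsilon>0$ the solutions converge smoothly on $[0,\ell-\varepsilon]$. On $[\ell-\varepsilon,\ell_j]$ the $\kappa_i$ are uniformly bounded by \eqref{kappa}, and by \eqref{bounds}
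$$q'\leq-2\omega_1\mu_1\leq-2\frac{m-1}{N-1}\,a.$$
Since $q(\ell-\varepsilon)\to0$ as $\varepsilon\to0$, it follows that $\ell_j\to\ell$. After rescaling $r$ linearly, the ratios $A_j/A$ and $B_j/B$ tend uniformly to $1$. Hence so does $\bar d_j/\bar d$, and $\Lambda_j\to\Lambda$.

Let $\alpha=a(\ell)$. By \eqref{Q} and \eqref{bounds}, on $\mathcal P_0$
$$\alpha^{m-1}b(\ell)^n=q_0^{m-1}(b_0+q_0)^n,\qquad b_*\leq b(\ell)\leq(1+c)(1+\alpha).$$
So $\alpha\to0$ as $q_0\to0$ and $\alpha\to\infty$ as $q_0\to\infty$, uniformly in $b_0$.

Two points of a slice $M\times\{x\}$ are at distance $\bar d\leq\pi\sqrt\alpha$. Since $f$ is non-constant on some slice, $\Lambda>1$ when $q_0$ is small.

Now let $q_0$ be large. By \eqref{kappa}, $\kappa_1\leq C$ wherever $a\geq1$, with $C$ independent of the barrier. Put $L_0=2\osc f$. A curve of length at most $L_0$ starting on the boundary stays in the region where $B>A\geq\sqrt\alpha\,e^{-CL_0}$. So pairs with $\bar d\leq L_0$ satisfy $d_G\leq\alpha^{-1/2}e^{CL_0}\bar d$. For the other pairs the quotient defining $\Lambda$ is at most $\frac12$. Hence $\Lambda\leq\frac12$ when $q_0$ is large.

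Consider the rectangle $\Omega=[b_*,c]\times[q_-,q_+]$, with $q_-$ small and $q_+$ large. The function
$$F_1=\dist(\cdot,\Omega\setminus\mathcal P_+)-\dist(\cdot,\Omega\setminus\mathcal P_-)$$
is positive on $\{b_0=b_*\}$, negative on $\{b_0=c\}$, and vanishes exactly on $\mathcal P_0\cap\Omega$. By Tietze's theorem there is a continuous function $F_2$ on $\Omega$ which equals the sign of $\Lambda-1$ on $\mathcal P_0\cap\Omega$, equals $1$ on $\{q_0=q_-\}$, and equals $-1$ on $\{q_0=q_+\}$. By the Poincar\'e--Miranda theorem $F_1$ and $F_2$ have a common zero. This is impossible, because $|F_2|=1$ on $\mathcal P_0\cap\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $s_G=m\rho_1+n\rho_2\leq0$, then $u$ is constant by uniqueness in the non-positive case. If $\rho_1=\rho_2>0$, the product is Einstein and is not a round sphere, so $u$ is constant by Obata's theorem. In the remaining case $s_G>0$ and $\rho_1>\max\{\rho_2,0\}$. Rescale $G$ so that $\rho_1=m-1$. The scalar curvature of $u^{p-2}G$ is positive, so a multiple of $u$ solves \eqref{yam}, and Theorem \ref{ricci} applies. The equality $Y=Y_X$ follows because the Yamabe constant of a closed manifold is attained by a positive solution.
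\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
We use the following case of \cite[Theorem 6.1]{BVV}. Let $(X^n,h)$ be closed with $\Ric_h\geq\rho_2h>0$. Let $2<p<\frac{2n}{n-2}$, with no upper bound if $n=2$, and let $0<(p-2)\lambda\leq\frac n{n-1}\rho_2$. Then every positive solution of $-\Delta_hv+\lambda v=v^{p-1}$ is constant.

By Theorem \ref{main}, a multiple of any conformal factor giving constant scalar curvature solves this equation, with $p=\frac{2N}{N-2}$ and $\lambda=s_G/a_N$. We have $(p-2)\lambda=\frac{m\rho_1+n\rho_2}{N-1}$. This is at most $\frac n{n-1}\rho_2$ exactly when $\rho_1\leq\frac n{n-1}\rho_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
The Einstein constants of the factors are $m-1$ and $(n-1)/t$. Corollary \ref{unique}, with the factors taken in the appropriate order, shows that (a) implies (b). The existence of a minimizer shows that (b) implies (c), and (c) implies (d). Finally, $\lambda_1(G_t)=\min\{m,n/t\}$ and $s_{G_t}=m(m-1)+n(n-1)/t$. So the inequality $s_{G_t}\leq(N-1)\lambda_1(G_t)$ is equivalent to (a).
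\end{proof}

\end{document}
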